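\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\tv}{\mathsf{t}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dw}{\,\mathrm{d}w}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\allowdisplaybreaks

\begin{document}

\title[Domain walls and the binormal curvature flow]{The motion of domain walls in the Landau--Lifshitz--Gilbert equation: Calibrations and convergence to the binormal curvature flow}
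\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sharp interface limit of the Landau--Lifshitz--Gilbert equation with easy-axis anisotropy. A curved domain wall does not in general move by mean curvature. It carries a rapidly varying in-plane angle, and the graph of the rescaled angle over the wall moves, in one more dimension, by a damped binormal curvature flow. We prove this with a rate, as long as the limit evolution is smooth. The estimate is uniform in the Gilbert damping and includes the conservative case. It applies to regular solutions in every dimension and, in the plane, to global solutions with bubbling. The proof rests on a time-dependent calibration that combines the magnetization with its topological charge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Laws of motion for diffuse interfaces are well understood when the field equation is a gradient flow and the transition layer has no internal structure. Much less is known when the dynamics is partly or fully Hamiltonian and the layer has a degree of freedom of its own. Both features are present in the equation by which Landau and Lifshitz \cite{LL} described domain walls in a ferromagnet. To our knowledge, no law of motion for curved walls has been derived rigorously from it, for any value of the damping.

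In the present work, we derive this law for the uniaxial model. The wall and its internal angle form a submanifold of codimension two in an auxiliary space. This submanifold moves by binormal curvature, to which the damping adds motion by mean curvature. The initial data need not be close to an asymptotic expansion: it suffices that their energy relative to the limiting wall tends to zero.

Our starting point is the notion of gradient flow calibrations of Fischer, Hensel, Laux, and Simon \cite{FHLS}. They bound the energy from below by a time-dependent null Lagrangian that is sharp along a smooth evolution, and they control the gap by testing the equation with a single transporting vector field. We show that this mechanism survives in a Hamiltonian problem. The task of the dissipation is then taken over by a virial estimate at the scale of the wall width.

\subsection{Domain walls in uniaxial ferromagnets}
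Let $\T$ be a flat torus of dimension $d\geq2$. The energy of a magnetization $m\colon\T\to\Sph$ is
\[
E_\eps[m]:=\int_\T\frac\eps2|\nabla m|^2+\frac1{2\eps}(1-m_3^2)\dx .
\]
With Gilbert damping $\alpha\geq0$, the Landau--Lifshitz--Gilbert equation reads
\begin{equation}\label{LLG}
\alpha\,\partial_tm+m\times\partial_tm=\tau:=\Delta m+|\nabla m|^2m+\eps^{-2}m_3(e_3-m_3m).
\end{equation}
Away from the poles $\pm e_3$ we write
\begin{equation}\label{coord}
m=(\sech s\cos\varphi,\ \sech s\sin\varphi,\ \tanh s).
\end{equation}

Let $\Gamma$ be a hypersurface with signed distance $\rho$ and normal $n=\nabla\rho$, and let $\Phi$ be a function on $\Gamma$. The wall described by $(\Gamma,\Phi)$ is
\begin{equation}\label{profile}
s=\frac{c\rho}{\eps},\qquad\varphi=\frac\Phi\eps,\qquad\text{where}\quad p:=\nabla^\Gamma\Phi,\quad c:=\sqrt{1+|p|^2}.
\end{equation}
To leading order its energy is $2\int_\Gamma c$, which is twice the area of the graph
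\[
\Sigma:=\{(x,\Phi(x)):x\in\Gamma\}\subset\T\times\R .
\]
The normal planes of $\Sigma$ have the orthonormal frame
\begin{equation}\label{frame}
\nu_1:=\frac1c(p,-1),\qquad\nu_2:=(n,0).
\end{equation}
Let $J$ be the rotation with $J\nu_1=\nu_2$ and $J\nu_2=-\nu_1$. The law that we derive relates the normal velocity $\mathbf V$ of $\Sigma$ to its mean curvature vector $\mathbf H$:
\begin{equation}\label{flow}
(\alpha+J)\mathbf V=\mathbf H .
\end{equation}
For $\alpha=0$ this is the binormal curvature flow of a space curve if $d=2$, and the skew mean curvature flow if $d\geq3$. In terms of the normal speed $v$ of $\Gamma$ and the normal time derivative $\partial^\circ_t$, it takes the form
\begin{equation}\label{system}
v+\frac\alpha c\,\partial_t^\circ\Phi=\Div_\Gamma\frac pc,\qquad
\alpha v-\frac1c\,\partial_t^\circ\Phi=-\Big(\mathrm{Id}-\frac{p\otimes p}{c^2}\Big):\nabla^\Gamma n .
\end{equation}

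The angle cannot be dropped, even if $\Phi=0$ initially. In that case, with $H_\Gamma=-\Div_\Gamma n$, the system \eqref{system} gives at time zero
\[
(1+\alpha^2)v=\alpha H_\Gamma,\qquad(1+\alpha^2)\partial_t^\circ v=\alpha\,\partial_t^\circ H_\Gamma-(1+\alpha^2)^{-1}\Delta_\Gamma H_\Gamma .
\]
Unless $H_\Gamma$ is locally constant, this is incompatible with $v=\mu H_\Gamma$ for every constant $\mu$.

\subsection{The sharp interface limit of the Landau--Lifshitz--Gilbert equation}
The static limit of the micromagnetic energy was identified by Anzellotti, Baldo, and Visintin \cite{ABV}. For the dynamics, the reduced model used in physics is due to Slonczewski \cite{Slon,MS}, who treats the position and the angle of the wall as conjugate variables. For small $p$, the system \eqref{system} reduces to the uniaxial form of his equations. Motion laws for curved walls in related models were obtained by formal asymptotics by Podio-Guidugli and Tomassetti \cite{PT}.

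The rigorous results that we know of concern one-dimensional walls or point defects. We mention the stability of walls in nanowires by Carbou and Labb\'e \cite{CL} and by C\^ote and Ignat \cite{CI}, the motion of straight N\'eel walls by Capella, Melcher, and Otto \cite{CMO}, and the motion of vortices by Kurzke, Melcher, Moser, and Spirn \cite{KMMS}. The techniques available for the scalar Allen--Cahn equation do not carry over directly. There is no comparison principle, and the surface tension $2c$ is itself an unknown.

The binormal flow is better known as the law of vortex filaments. For the Gross--Pitaevskii equation, Jerrard \cite{Jer} derived it for round spheres. Recently, del Pino, Juneman, Musso, and Wei \cite{dPJMW} constructed solutions that follow any given smooth flow of closed embedded curves. Jerrard and Smets \cite{JS} proved weak-strong uniqueness for the binormal flow itself. Their functional is built from an extension of the tangent field, and it is the sharp interface counterpart of ours.

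\subsection{Gradient flow calibrations and calibrations for domain walls}
A gradient flow calibration in the sense of \cite{FHLS} consists of an extension $\xi$ of the normal, whose length decays quadratically, and a velocity field $B$ that transports it. Fischer, Laux, and Simon \cite{FLS} used such a pair for the Allen--Cahn equation. In our setting the relative energy is
\begin{equation}\label{relintro}
\cE=E_\eps[m]-\int_\T\frac gc\Big(n\cdot\nabla m_3+\eps\,m\cdot\big((p\cdot\nabla)m\times(n\cdot\nabla)m\big)\Big)\dx ,
\end{equation}
where $g$ equals one on the wall and decays quadratically away from it. For $p=0$ this is the analogue of the functional in \cite{FLS}. The second null Lagrangian is the topological charge density. It is needed to account for the energy stored in the angle.

\begin{table}[ht]
\begin{tabular}{ll}
\emph{Gradient flow calibrations}&\emph{Calibrations for domain walls}\\[1mm]
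Vector field $\xi$ extending the normal&Two-form $\omega$ extending $\nu_1\wedge\nu_2$\\
$1-|\xi|\gtrsim\rho^2$&$1-|\omega|\gtrsim\rho^2$\\
$B$ transports $\xi$&$B$ transports $\omega$\\
$\xi\cdot B=-\Div\xi+O(\rho)$&$B-\alpha\Omega B=\Div\omega+O(\rho)$\\
Linear errors absorbed by dissipation&Linear error removed by a virial estimate\\[1mm]
\end{tabular}
\caption{The two notions of calibration. See Definition~\ref{DefCal}.}
\end{table}

Several ingredients are borrowed. The lower bound by the topological charge goes back to Belavin and Polyakov \cite{BP}, and the conservation law for this charge to Papanicolaou and Tomaras \cite{PaTo}. Viewing an anisotropy as a twist in an extra dimension is a known device in field theory, see Abraham and Townsend \cite{AT}. The main obstacle, a term that is linear in the failure of equipartition, was met by Abels, Fischer, and Moser \cite{AFM} for a Navier--Stokes/Allen--Cahn system. They control it by the dissipation, which requires a mobility much larger than $\eps^2$. We remove it without any dissipation, by a correction in the spirit of normal forms \cite{Sha}.

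\section{Main results}

\subsection{Convergence and quantitative stability}
Let $\Gamma_t$ bound the open set $O_t$, with $\rho>0$ in $O_t$. We set $\chi=1$ in $O_t$ and $\chi=-1$ elsewhere. The relative energy $\cE\geq0$ is the functional \eqref{relintro}; its precise definition is \eqref{defE} below. We distinguish the damping $\alpha_0$ of the limit flow from the damping $\alpha$ in \eqref{LLG}, which may depend on $\eps$.

\begin{theorem}[Sharp interface limit]\label{Main}
Let $d\geq2$, $\alpha_0\geq0$, and $\Lambda\geq1$. Let $(\Gamma,\Phi)$ be a strong solution with damping $\alpha_0$ on $[0,T]$ in the sense of Definition~\ref{DefStrong}. There exist $C,\gamma>0$, depending only on these data, with the following property.

Let $\eps\in(0,\frac12]$, $\alpha\in[\frac{\alpha_0}2,\Lambda]$, and $T'\leq T$. Let $m$ be a piecewise regular solution of \eqref{LLG} on $[0,T']$ in the sense of Definition~\ref{DefPR}, with $E_\eps[m(0)]\leq\Lambda$. Then for all $t\in[0,T']$
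\begin{align}
\cE(t)&\leq C\big(\cE(0)+\eps+|\alpha-\alpha_0|\big)^\gamma,\label{est1}\\
\|m_3(t)-\chi(t)\|_{L^1}&\leq C\Big(\sup_{[0,t]}\cE^{1/2}+\eps+\|m_3(0)-\chi(0)\|_{L^1}\Big).\label{est2}
\end{align}
If $\alpha=\alpha_0>0$, we have in addition
\begin{equation}\label{est3}
\cE(t)\leq e^{Ct}\cE(0).
\end{equation}
Finally, there are smooth initial data with $E_\eps[m(0)]\leq C$, $\cE(0)\leq C\eps^2$, and $\|m_3(0)-\chi(0)\|_{L^1}\leq C\eps$.
\end{theorem}

\begin{proof}
Theorem~\ref{ThmExist} provides calibrations for $(\Gamma,\Phi)$, so that Theorem~\ref{ThmStab} yields \eqref{est1} and \eqref{est3}. The bound \eqref{est2} is Lemma~\ref{LemBulk}, and the initial data are given by Lemma~\ref{LemData}.
\end{proof}

For fixed positive damping and these data, the error in $L^1$ is thus of the order of the wall width. The angle is visible in the limits of the spin current and of the energy density.

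\begin{corollary}\label{Cor}
Consider solutions $m^\eps$ as in Theorem~\ref{Main}, with $\eps\to0$, $\alpha\to\alpha_0$, $\cE(0)\to0$, and $m_3^\eps(0)\to\chi(0)$ in $L^1$. Then for every $t\in[0,T']$ we have $m^\eps(t)\to\chi(t)e_3$ in $L^1$ and, in the sense of measures,
\begin{align*}
m_1^\eps\nabla m_2^\eps-m_2^\eps\nabla m_1^\eps&\rightharpoonup\frac{2p}{c}\,\mathcal H^{d-1}\llcorner\Gamma_t,\\
\frac\eps2|\nabla m^\eps|^2+\frac{1-(m_3^\eps)^2}{2\eps}&\rightharpoonup2c\,\mathcal H^{d-1}\llcorner\Gamma_t .
\end{align*}
\end{corollary}

\begin{remark}\label{RemScope}
Theorem~\ref{Main} is a statement about a given solution on its interval of existence.
\begin{itemize}
\item[i)] For $d=2$ and $\alpha>0$, all data in $H^1$ have a global piecewise regular solution, so we may take $T'=T$. This is Struwe's construction \cite{Str} as adapted in \cite{GH,Har}. These papers treat the exchange energy alone; the anisotropy adds a smooth bounded term of order zero, which does not affect the construction.
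\item[ii)] For $d=2$ and $\alpha_0=0$, let $\alpha\to0$ in i) at fixed $\eps$. We obtain a global weak solution of the conservative equation that satisfies \eqref{est1} and \eqref{est2}, with $\sup\cE$ in \eqref{est2} replaced by the bound \eqref{est1}. See Section~\ref{SecBulk}.
\item[iii)] For $d\geq3$ we make no claim beyond the lifespan of the piecewise regular solution. In particular, Bloch points are not covered.
\end{itemize}
The exponent $\gamma$ deteriorates as $T$ grows, and we do not claim that it is optimal.
\end{remark}

\subsection{Calibrations for domain walls}
We first lift the problem. Let $\mathsf R_\theta$ be the rotation about $e_3$ by the angle $\theta$, and set
\[
M(x,z,t):=\mathsf R_{-z/\eps}\,m(x,t),\qquad D:=(\nabla,\partial_z),\qquad Z:=e_3\times m .
\]
We write $iX:=m\times X$ for $X$ tangent to $\Sph$ at $m$, which defines the multiplication of tangent vectors by complex numbers. Then $\partial_zM=-Z/\eps$ at $z=0$, and $E_\eps[m]=\frac\eps2\int|DM|^2$. Moreover, $\tau$ is the tangential part of $D_aD_aM$. Here and below, the indices $a,b,l$ are summed from $1$ to $d+1$. Equation \eqref{LLG} becomes the isotropic equation
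\[
(\alpha+i)\partial_tM=\tau .
\]
The charge density is $q_{ab}:=\la iD_aM,D_bM\ra$, and we write $q(\mathbf a,\mathbf b)$ for the associated bilinear form. All scalar quantities and all test fields on $\T\times\R$ are independent of $z$. We evaluate them at $z=0$ and integrate over $\T$.

Fix $r\in(0,\frac14]$ such that normal coordinates are valid in $\cU_t:=\{|\rho(\cdot,t)|<4r\}$ for all $t\in[0,T]$. We extend $p,c,\nu_1,\nu_2$ to $\cU_t$, constant along normal lines. Let $\beta=\beta(\rho)\in[0,1]$ be a smooth cutoff that equals one for $|\rho|\leq r$ and is supported in $|\rho|<2r$. We define
\begin{align*}
g&:=\beta(1-\rho^2),&\omega&:=g(\nu_1\otimes\nu_2-\nu_2\otimes\nu_1),\\
F_b&:=\partial_a\omega_{ab},&(\Omega B)_b&:=B_a\omega_{ab}.
\end{align*}
Thus $\Omega=gJ$ on the normal planes, $\Omega=0$ on their orthogonal complements, and $\rho^2\leq C(1-g)\leq C\rho^2$ on $\T$. The relative energy is
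\begin{equation}\label{defE}
\cE:=\eps\int_\T\fe\dx,\qquad\fe:=\frac12|DM|^2-\frac12\omega_{ab}q_{ab}.
\end{equation}
We call a vector in $\R^{d+1}$ \emph{tangential} if it is orthogonal to $\nu_1$ and $\nu_2$.

\begin{definition}[Calibrations]\label{DefCal}
Let $B(x,t)\in\R^{d+1}$ be smooth and supported in $\{|\rho|<2r\}$, and denote $\partial_t+B\cdot D$ by a dot. The pair $(\omega,B)$ is a \emph{calibration with damping $\alpha_0$} if the following conditions hold in $\cU_t$.
\begin{itemize}
\item The form $\omega$ is approximately transported: for $k=1,2$ and all tangential unit vectors $\tv$,
\begin{equation}\label{C1}
|\dot g|\leq C\rho^2,\qquad|\tv\cdot\dot\nu_k+\nu_k\cdot D_\tv B|\leq C|\rho| .
\end{equation}
\item The velocity approximately satisfies the law of motion:
\begin{equation}\label{C2}
|B-\alpha_0\Omega B-F|\leq C|\rho| .
\end{equation}
\end{itemize}
With $B_{kk'}:=\nu_k\cdot D_{\nu_{k'}}B$, the \emph{shear} of the calibration is the function
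\[
\kappa:=(B_{11}-B_{22})+i(B_{12}+B_{21})\quad\text{on }\Gamma_t,
\]
extended to be constant along normal lines. The calibration is \emph{exact} if the left-hand side of \eqref{C2} vanishes identically. It is \emph{conformal} if $\kappa=0$.
\end{definition}

\begin{theorem}[Stability of calibrated walls]\label{ThmStab}
Let $\eps$, $\alpha$, and $m$ be as in Theorem~\ref{Main}. If there is an exact calibration with damping $\alpha_0$, then \eqref{est1} holds. If there is a conformal calibration with damping $\alpha_0=\alpha>0$, then \eqref{est3} holds.
\end{theorem}

\begin{theorem}[Existence of calibrations]\label{ThmExist}
Every strong solution with damping $\alpha_0$ admits an exact calibration and a conformal calibration, both with damping $\alpha_0$.
\end{theorem}

\subsection{Basic definitions}
\begin{definition}[Strong solutions]\label{DefStrong}
Let $\Gamma_t=\partial O_t\subset\T$, $t\in[0,T]$, be a smooth family of closed embedded hypersurfaces, and let $\Phi$ be smooth on $\bigcup_t\Gamma_t\times\{t\}$. We call $(\Gamma,\Phi)$ a \emph{strong solution with damping $\alpha_0$} if the graphs $\Sigma_t$ satisfy $(\alpha_0+J)\mathbf V=\mathbf H$.
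\end{definition}

Strong solutions exist for a short time from all smooth data. For $\alpha_0>0$ the flow is parabolic, for $\alpha_0=0$ see \cite{Song}, and being a graph over an embedded hypersurface is an open condition.

\begin{definition}[Piecewise regular solutions]\label{DefPR}
A map $m\in C([0,T'];L^2(\T;\Sph))$ with $m(0)\in H^1$ is a \emph{piecewise regular solution} if there are times $0=t_0<\dots<t_N=T'$ with the following properties. The map is a smooth solution of \eqref{LLG} on each $\T\times(t_{k-1},t_k)$, and $m(t)\to m(t_{k-1})$ in $H^1$ as $t\downarrow t_{k-1}$.
\end{definition}

The energy identity on each interval and weak lower semicontinuity give
\begin{equation}\label{energy}
E_\eps[m(t)]+\alpha\eps\int_0^t\!\!\int_\T|\partial_tm|^2\leq E_\eps[m(0)]\leq\Lambda .
\end{equation}
In particular, $\|Z\|_{L^2}^2\leq2\Lambda\eps$ and $\|DM\|^2_{L^2}\leq2\Lambda/\eps$. Constants $C$ and the symbol $O(\cdot)$ depend only on the strong solution, $\alpha_0$, and $\Lambda$.

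\subsection{Relative energy inequality and virial estimate}
In $\cU_t$ we abbreviate $D_k:=D_{\nu_k}$ for $k=1,2$ and set
\begin{equation}\label{defI}
Y:=D_1M+iD_2M,\qquad I:=\int_\T\beta c\,\la Y,\kappa Z\ra\dx .
\end{equation}
The field $Y$ measures the failure of $M$ to be holomorphic in the normal planes. The term $I$ is linear in $Y$, so a direct estimate only gives $|I|\leq C\cE^{1/2}$.

\begin{proposition}[Relative energy inequality]\label{PropRel}
Let $(\omega,B)$ be a calibration with damping $\alpha_0$, and let $m$ be a smooth solution of \eqref{LLG}. With $W:=\partial_tM+D_BM$ we have
\[
\ddt\cE\leq\eps\int_\T\big(-\alpha|W|^2+\la W,\mathcal R\ra\big)\dx-I+C\cE .
\]
The residual $\mathcal R$ satisfies
\begin{equation}\label{Res}
|\mathcal R|\leq C|\alpha-\alpha_0||DM|+C\alpha_0\sqrt\fe+|B-\alpha_0\Omega B-F||DM| .
\end{equation}
\end{proposition}

\begin{proposition}[Virial estimate]\label{PropVir}
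For each $R\geq1$ there is a functional $K_R(t,m)$, continuous on $[0,T]\times L^2(\T;\Sph)$, such that $|K_R|\leq CR\eps^2$ whenever $E_\eps[m]\leq\Lambda$. Along smooth solutions of \eqref{LLG} with $E_\eps[m]\leq\Lambda$ and $0\leq\alpha\leq\Lambda$ it satisfies
\[
\Big|\ddt K_R-I\Big|\leq CR\,\cE+Ce^{-2R}+CR\eps\Big(1+\alpha\eps\int_\T|\partial_tm|^2\dx\Big).
\]
The constant is independent of $R$, $\eps$, and $\alpha$.
\end{proposition}

\subsection{Structure of the paper}
Section~\ref{SecOut} explains the strategy. In Section~\ref{SecStab} we prove Proposition~\ref{PropRel}, Theorem~\ref{ThmStab}, and the bulk estimate. Section~\ref{SecVir} is devoted to Proposition~\ref{PropVir}. The calibrations and the initial data are constructed in Section~\ref{SecExist}.

\section{Outline of the strategy}\label{SecOut}
This section is heuristic and is not used in the proofs.

\subsection{Idea of proof for positive damping}
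In the holomorphic coordinate $\zeta:=\varphi+is$ on the sphere, the lift of \eqref{profile} satisfies $\eps D\zeta=c(\nu_1+i\nu_2)$ on the wall. The level sets of $M$ on the wall are therefore vertical translates of $\Sigma$, and $M$ is holomorphic across them. This suggests calibrating the energy by the normal area form of $\Sigma$.

We differentiate $\cE$ in time and add the stress balance tested with $B$, as in \cite{FHLS}. All terms become quadratic in the error except one, which pairs the shear of $B$ with $Y$. For positive damping we may change $B$ by $O(\rho)$, since the dissipation absorbs the resulting residual. This freedom suffices to remove the shear. It parallels the additional conditions on the symmetric part of $\nabla B$ that are recorded in \cite{FHLS} with a view to diffuse interfaces.

\subsection{Idea of proof for vanishing damping}
Without dissipation no residual is allowed, and $B$ has to be the divergence-free field $F$. This field squeezes the wall at a rate which in general differs from the rate of change of the optimal width $\eps/c$. The true solution corrects its width through fast oscillations, so $I$ should be the time derivative of a small quantity $K$.

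The gradient of $K$ at a wall must be $\kappa sZ$. The natural candidate involves $\nabla m$, and its time derivative contains cubic terms in $\nabla m$ that the energy does not control. We use instead a functional of the values of $m$ at pairs of points on a normal line. The factor $s$ is unbounded and is truncated at a height $R$. This costs a factor $R$ in the Gronwall constant and an error $e^{-2R}$, a balance that still yields \eqref{est1}.

\section{Stability of calibrated walls}\label{SecStab}

\subsection{Coercivity of the relative energy}
Let $D_\top M$ be the derivative in the tangential directions. Define
\[
A_a:=D_aM+\omega_{ab}\,iD_bM\quad\text{on }\T,\qquad P:=\eps\nabla m-(p+icn)Z\quad\text{in }\cU_t,
\]
and write $A_{\mathbf a}:=\mathbf a_aA_a$ for a vector $\mathbf a$.

\begin{lemma}\label{LemCoer}
On $\T$ we have $|Z|\leq\eps|DM|$ and $\rho^2|DM|^2+|A|^2\leq C\fe$. In $\cU_t$ we have
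\begin{equation}\label{coer}
|Y|+|D_\top M|+|D_1M-\eps^{-1}cZ|+\eps^{-1}|P|\leq C\sqrt\fe
\end{equation}
and, for tangential $\tv$,
\begin{equation}\label{A}
A_{\nu_1}=Y+O(\rho^2|DM|),\qquad A_{\nu_2}=-iY+O(\rho^2|DM|),\qquad A_\tv=D_\tv M .
\end{equation}
Moreover, $\cE$ is lower semicontinuous under convergence of $t$ and weak $H^1$ convergence of $m$.
\end{lemma}

\begin{proof}
The first bound follows from $\partial_zM=-Z/\eps$. Outside $\cU_t$ we have $\fe=\frac12|DM|^2$. Inside,
\begin{equation}\label{squares}
\fe=\frac12|D_\top M|^2+\frac g2|Y|^2+\frac{1-g}2\big(|D_1M|^2+|D_2M|^2\big).
\end{equation}
This controls $\rho^2|DM|^2$, $|D_\top M|^2$, and $|Y|^2$. The identities $A_{\nu_1}=D_1M+g\,iD_2M$ and $A_{\nu_2}=D_2M-g\,iD_1M$ give \eqref{A} and the bound on $A$.

The vertical unit vector is the sum of $-\nu_1/c$ and a tangential vector. Hence $Z/\eps=D_1M/c+O(|D_\top M|)$. Together with $D_2M=iD_1M-iY$, this yields
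\[
\eps DM=c(\nu_1+i\nu_2)Z+O(\eps\sqrt\fe).
\]
The first $d$ components give the bound on $P$.

Finally, \eqref{squares} is a sum of squares of expressions that are affine in $\nabla m$, with bounded coefficients that are continuous in $(x,t,m)$. This implies lower semicontinuity.
\end{proof}

\subsection{Relative energy inequality: Proof of Proposition~\ref{PropRel}}
\begin{proof}
\textit{Step 1: Four identities.} Since $\la i\partial_tM,\partial_tM\ra=0$, the energy satisfies
\begin{equation}\label{id1}
\ddt\int\frac12|DM|^2=-\alpha\int|\partial_tM|^2 .
\end{equation}
We have $\partial_b\big(\frac12|DM|^2\delta_{ab}-\la D_aM,D_bM\ra\big)=-\la\tau,D_aM\ra$. Testing with $B$ gives
\begin{equation}\label{id2}
0=\int\frac12|DM|^2\Div B-\partial_aB_l\la D_aM,D_lM\ra-\la(\alpha+i)\partial_tM,D_BM\ra .
\end{equation}

The pullback of the area form of $\Sph$ is closed in space-time. With $q_{tb}:=\la i\partial_tM,D_bM\ra$ we thus have $\partial_tq_{ab}=\partial_aq_{tb}-\partial_bq_{ta}$, and therefore
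\begin{equation}\label{id3}
\ddt\int\frac12\omega_{ab}q_{ab}=\int\frac12\partial_t\omega_{ab}\,q_{ab}-\la i\partial_tM,D_FM\ra .
\end{equation}
Likewise $\partial_lq_{ab}+\partial_aq_{bl}+\partial_bq_{la}=0$. Multiplying by $\frac12B_l\omega_{ab}$ and integrating by parts gives
\begin{equation}\label{id4}
\int q(B,F)=\int\frac12(\omega_{ab}\Div B+D_B\omega_{ab})q_{ab}+\partial_aB_l\,\omega_{ab}q_{bl}.
\end{equation}

\textit{Step 2: Completing the square.} We subtract \eqref{id3} from \eqref{id1} and add \eqref{id2}. Inserting $\partial_tM=W-D_BM$, the terms containing $\partial_tM$ become
\[
-\alpha\la\partial_tM,W\ra+\la i\partial_tM,D_{F-B}M\ra=-\alpha|W|^2+\la W,\mathcal R\ra-q(B,F),
\]
where $\mathcal R:=\alpha D_BM+iD_{B-F}M$. Since $A_B=D_BM+iD_{\Omega B}M$, we have
\[
\mathcal R=(\alpha-\alpha_0)D_BM+\alpha_0A_B+iD_{B-\alpha_0\Omega B-F}M,
\]
which proves \eqref{Res}. Next we use \eqref{id4} and $\la D_aM,D_lM\ra+\omega_{ab}q_{bl}=\la A_a,D_lM\ra$. The result is
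\[
\ddt\int\fe=\int-\alpha|W|^2+\la W,\mathcal R\ra+\fe\Div B-Q,
\]
with
\[
Q:=\partial_aB_l\la A_a,D_lM\ra+\frac12\dot\omega_{ab}q_{ab}.
\]

\textit{Step 3: The form $Q$.} It vanishes outside $\cU_t$. Inside, we expand in an orthonormal basis consisting of $\nu_1$, $\nu_2$, and tangential vectors $\tv$. By Lemma~\ref{LemCoer}, the terms of the first sum with $l$ tangential are $O(\fe)$. By \eqref{A} and $D_2M=iD_1M-iY$, the terms with $a$ and $l$ normal add up to
\[
(B_{11}-B_{22})\la Y,D_1M\ra+(B_{12}+B_{21})\la Y,iD_1M\ra+O(\fe)=\la Y,\kappa D_1M\ra+O(\fe).
\]
Here we used $|\rho||Y||DM|\leq C\fe$ to freeze the coefficients on the wall. The remaining terms of the first sum are $\sum_{k,\tv}(\nu_k\cdot D_\tv B)\la D_\tv M,D_kM\ra$.

For the second sum, we have
\[
\frac12\dot\omega_{ab}q_{ab}=\dot g\,q(\nu_1,\nu_2)+g\,q(\dot\nu_1,\nu_2)+g\,q(\nu_1,\dot\nu_2).
\]
The first term is $O(\fe)$ by \eqref{C1}. Since $\dot\nu_k\perp\nu_k$ and $q$ is skew, only the tangential parts of $\dot\nu_1,\dot\nu_2$ contribute to the other two. Moreover,
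\[
q(\tv,\nu_2)=\la D_\tv M,D_1M\ra+O(\fe),\qquad q(\nu_1,\tv)=\la D_\tv M,D_2M\ra+O(\fe).
\]
Altogether,
\[
Q=\la Y,\kappa D_1M\ra+\sum_{k,\tv}(\tv\cdot\dot\nu_k+\nu_k\cdot D_\tv B)\la D_\tv M,D_kM\ra+O(\fe).
\]
The sum is $O(\fe)$ by \eqref{C1}. By \eqref{coer} and $1-\beta\leq C\rho^2$, we conclude that $\eps\int Q=I+O(\cE)$.
\end{proof}

\subsection{Quantitative stability: Proof of Theorem~\ref{ThmStab}}
\begin{proof}
\textit{Step 1: Conformal calibrations.} Here $I=0$, and $|\mathcal R|\leq C\sqrt\fe$ by \eqref{Res} and \eqref{C2}. Young's inequality gives $\ddt\cE\leq C\cE$ on each interval of smoothness. At the times $t_k$, the function $\cE$ is continuous from the right and, by Lemma~\ref{LemCoer}, lower semicontinuous from the left. This proves \eqref{est3}.

\textit{Step 2: Exact calibrations.} If $\alpha=0$, then $\alpha_0=0$ and $\mathcal R=0$. If $\alpha>0$, the assumption $\alpha_0\leq2\alpha$ gives $|\alpha-\alpha_0|\leq\alpha$ and $\alpha_0^2/\alpha\leq2\alpha_0$. Hence
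\[
\eps\int-\alpha|W|^2+\la W,\mathcal R\ra\leq\frac\eps{4\alpha}\int|\mathcal R|^2\leq C|\alpha-\alpha_0|+C\cE .
\]
We add Propositions~\ref{PropRel} and~\ref{PropVir}, so that $I$ cancels, and integrate in time using \eqref{energy}. The times $t_k$ are treated as in Step~1, because $K_R$ is continuous there. For all $R\geq1$ and $t'\leq t$ we obtain
\begin{equation}\label{osg}
\cE(t)\leq\cE(t')+C_0R\int_{t'}^t\cE+C\big(R\eps+e^{-2R}+|\alpha-\alpha_0|\big).
\end{equation}

\textit{Step 3: Iteration.} Let $\mathcal X:=\cE+\eps+|\alpha-\alpha_0|$, and note that $\mathcal X\leq C$. Let $0\leq t-t'\leq\frac1{4C_0}$. If $\mathcal X(t')\leq e^{-1}$, we choose $R=|\log\mathcal X(t')|$. Gronwall's lemma applied to \eqref{osg} gives
\[
\mathcal X(t)\leq C\mathcal X(t')^{3/4}|\log\mathcal X(t')|\leq C\mathcal X(t')^{1/2}.
\]
If $\mathcal X(t')>e^{-1}$, the bound $\mathcal X(t)\leq C\mathcal X(t')^{1/2}$ is trivial. Iterating yields \eqref{est1} with $\gamma=2^{-\lceil4C_0T\rceil}$.
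\end{proof}

\subsection{The bulk error: Proof of Corollary~\ref{Cor}}\label{SecBulk}
\begin{lemma}\label{LemBulk}
In the setting of Theorem~\ref{Main}, the estimate \eqref{est2} holds.
\end{lemma}

\begin{proof}
We have $|\nabla m_3|\leq|Z||\nabla m|\leq\eps|DM|^2$. Lemma~\ref{LemCoer} and the Cauchy--Schwarz inequality therefore give $\int|\rho||\nabla m_3|\leq C\cE^{1/2}$.

Follow one connected component $O$ of $\T\setminus\Gamma_t$ in time. Let $\bar m(t)$ be the mean of $m_3$ over the connected smooth domain $O':=O\cap\{|\rho|>r\}$. We apply Poincar\'e's inequality on $O'$. In $O\setminus O'$ we compare the value at distance $|\rho|$ with the value at distance $|\rho|+r$ on the same normal line. This yields
\[
\int_O|m_3-\bar m|\leq C\int_O|\rho||\nabla m_3|\leq C\cE^{1/2}.
\]
As $\int1-m_3^2\leq C\eps$, it follows that $1-|\bar m|\leq C(\cE^{1/2}+\eps)$.

We may assume that the bracket in \eqref{est2} is small, since otherwise there is nothing to prove. Then $|\bar m|\geq\frac12$ on $[0,t]$, and $\bar m(0)$ has the sign of $\chi$ on $O$. Since $\bar m$ is continuous, it keeps this sign. The claim follows.
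\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
The convergence in $L^1$ follows from \eqref{est1}, \eqref{est2}, and $\|Z\|_{L^2}\to0$. Since $\nabla m_3$ is bounded in $L^1$, we get $\nabla m_3\rightharpoonup2n\,\mathcal H^{d-1}\llcorner\Gamma_t$.

The spin current equals $\la\nabla m,Z\ra$, and $\nabla m_3=\la\nabla m,iZ\ra$. By \eqref{coer}, the following identities hold up to $O(\cE^{1/2})$ in $L^1(\cU_t)$:
\[
\la\nabla m,Z\ra=\frac{p|Z|^2}\eps,\qquad n\cdot\nabla m_3=\frac{c|Z|^2}\eps,\qquad\frac\eps2|DM|^2=\frac{c^2|Z|^2}\eps .
\]
On $\{|\rho|>r\}$ all three left-hand sides are $O(\cE)$ in $L^1$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Remark~\ref{RemScope} ii)]
The equation may be written as
\[
\partial_tm=-\Div(m\times\nabla m)-\eps^{-2}m_3\,m\times e_3+\alpha\,m\times\partial_tm .
\]
By \eqref{energy}, the last term tends to zero in $L^2(\T\times(0,T))$ as $\alpha\to0$, and the other two are bounded in $H^{-1}$. A subsequence thus converges in $C([0,T];L^2)$, and weakly in $H^1$ at each time, to a weak solution with $\alpha=0$. The estimates are uniform in $\alpha$ and pass to the limit by Lemma~\ref{LemCoer}.
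\end{proof}

\section{The virial estimate: Proof of Proposition~\ref{PropVir}}\label{SecVir}
We use the coordinate $\zeta=\varphi+is\in\mathbb C/2\pi\mathbb Z$ from \eqref{coord}. In this coordinate $|Z|=\sech s$ and $\mathrm dm=\mathrm d\zeta\,Z$. The gradient of a function $f$ on $\Sph$ is $\cosh^2\!s\,(\partial_\varphi f+i\partial_sf)Z$. Away from the poles, the definition of $P$ reads
\begin{equation}\label{gradzeta}
\eps\nabla\zeta=p+icn+O(|P|/|Z|).
\end{equation}
The covariant derivative $\mathbf D$ along $M$ satisfies $\mathbf D_aZ=m_3\,iD_aM$.

\begin{proof}
\textit{Step 1: A function of two points on the sphere.} Let $y$ be smooth and odd, with $y(s)=s$ for $|s|\leq R$, $|y|\leq2R$, and $|y'|+|y''|+|y'''|\leq C$. Set
\begin{align*}
h&:=y\sech^2,&h_1(s)&:=\int_{-\infty}^sh,\\
h_2(s)&:=\int_0^sh_1,&G&:=h-64h_2 .
\end{align*}
Since $h$ is odd, $|h_1|\leq CR\sech^2$. Hence $G$ is bounded, and its first three derivatives are bounded by $CR\sech^2$.

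Let $\eta(w):=4e^{-8|w|}$, so that $\eta-\frac1{64}\eta''=\delta_0$. Since $G''=h''-64h$, we obtain
\begin{equation}\label{deconv}
G-\eta*G=-\tfrac1{64}\,\eta*G''=h .
\end{equation}

Let $\psi\colon\mathbb C/2\pi\mathbb Z\to\R$ be smooth and odd, supported in $\{|\zeta|<1\}$, with $\psi(\zeta)=\operatorname{Re}\zeta$ near zero. For $w\in\R$ and points $m,m'$ with coordinates $\zeta,\zeta'$, define
\[
f_w(m,m'):=\psi(\zeta'-\zeta-iw)\big(G(s')-G(s)\big),\qquad u_w:=\cosh^2\!s\,(\partial_\varphi+i\partial_s)f_w .
\]
Both are set to zero if $m$ or $m'$ is a pole. Then $f_w(m,m')=f_{-w}(m',m)$, and $f_w$ is invariant under simultaneous rotations about $e_3$.

On the support of $f_w$ we have $|s'-s|\leq|w|+1$. Thus the values of $|Z|$ at the two points differ at most by a factor $Ce^{|w|}$. The bounds on $G$ give
\begin{equation}\label{fbounds}
|f_w|\leq CRe^{3|w|}|Z(m)|^2,\qquad|u_w|+|\partial u_w|+|\partial^2u_w|\leq CRe^{3|w|},
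\end{equation}
where $\partial$ denotes derivatives in $(\zeta,\zeta')$. In particular, $f_w\in C^1(\Sph\times\Sph)$, and its gradient in the first argument is $u_wZ$.

At $\zeta'=\zeta+iw$ we have $\partial_sf_w=0$ and $\partial_\varphi f_w=G(s)-G(s+w)$. Let $\tilde u_w:=(\partial_s+\partial_{s'})u_w$. By \eqref{deconv} and differentiation in $s$,
\begin{equation}\label{key}
\int\eta(w)\,u_w(\zeta,\zeta+iw)\dw=y(s),\qquad\int\eta(w)\,\tilde u_w(\zeta,\zeta+iw)\dw=y'(s).
\end{equation}

\textit{Step 2: The functional and its gradient.} For $x\in\cU_t$ put
\[
x_w:=x+\eps w\,n/c,\qquad\beta_w:=\beta(\rho+\eps w/c).
\]
If $\beta\beta_w\neq0$, the segment from $x$ to $x_w$ lies on a normal line in $\{|\rho|<2r\}$. On this set $\eps|w|\leq C$ and $\nabla x_w=\mathrm{Id}+O(\eps|w|)$, and the map $x\mapsto x_w$ is injective with Jacobian bounded from above and below. Write $\mathrm dx=\mathcal J\,\mathrm d\rho\,\mathrm d\mathcal H^{d-1}$, so that $\mathcal J=1+O(\rho)$. We define
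\[
K_R:=\frac\eps2\iint\eta(w)\frac{\operatorname{Re}\kappa}{\mathcal J}\,\beta\beta_w\,f_w\big(m(x),m(x_w)\big)\dw\dx+\eps\int\operatorname{Im}\kappa\;\beta\,h_1(s)\dx .
\]
It is continuous in $(t,m)$, and $|K_R|\leq CR\eps\|Z\|_{L^2}^2\leq CR\eps^2$.

In normal coordinates, the substitution $(\rho,w)\mapsto(\rho+\eps w/c,-w)$ exchanges the two arguments of $f_w$ and preserves all weights. The $L^2$ gradient of $K_R$ is therefore $\eps U$, where $U=uZ$ and
\[
u:=\frac{\operatorname{Re}\kappa}{\mathcal J}\,\beta\int\eta(w)\beta_w\,u_w\big(\zeta(x),\zeta(x_w)\big)\dw+i\operatorname{Im}\kappa\;\beta\,y(s).
\]
By \eqref{fbounds} we have $|u|\leq CR$, and hence $\|U\|_{L^2}\leq CR\sqrt\eps$.

The explicit dependence of $K_R$ on time enters through the smooth weights and through $\partial_tx_w=O(\eps|w|)$. Its contribution is at most $CR\eps\int(|Z|^2+\eps|Z||\nabla m|)\leq CR\eps^2$. Thus
\begin{equation}\label{dK}
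\ddt K_R=\eps\int\la\partial_tm,U\ra+O(R\eps^2).
\end{equation}

\textit{Step 3: The derivative of $u$.} Let $\tilde\kappa:=\beta^2\mathcal J^{-1}\operatorname{Re}\kappa+i\beta\operatorname{Im}\kappa$, so that $\tilde\kappa=\beta\kappa+O(\beta|\rho|)$. We claim that on $\{Z\neq0\}$
\begin{equation}\label{gradu}
\eps(\nabla u)Z=\tilde\kappa\,c\,y'(s)\,nZ+\mathcal S,\qquad\|\mathcal S\|_{L^2}\leq CR\big(\sqrt{\eps\cE}+\eps^{3/2}\big).
\end{equation}

Derivatives falling on the weights contribute $O(R\eps|Z|)$ to $\mathcal S$. For the term containing $y(s)$, the claim then follows from \eqref{gradzeta}. For the integral term we use \eqref{gradzeta} at $x$ and at $x_w$, where $p$, $c$, and $n$ take the same values. By rotation invariance, $(\partial_\varphi+\partial_{\varphi'})u_w=0$. Hence
\begin{multline*}
|Z(x)|\,\Big|\eps\nabla\big[u_w(\zeta(x),\zeta(x_w))\big]-cn\,\tilde u_w(\zeta(x),\zeta(x_w))\Big|\\
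\leq CRe^{4|w|}\big(|P(x)|+|P(x_w)|+\eps|Z(x)|\big).
\end{multline*}

It remains to replace $\zeta(x_w)$ by $\zeta(x)+iw$. Let $\Psi_w$ be the flow on $\Sph$ of the vector field $iZ=e_3-m_3m$. It acts as $\zeta\mapsto\zeta+iw$, and the field has Lipschitz constant at most $2$. Along the normal line,
\[
\frac{\mathrm d}{\mathrm dw}m(x_w)=iZ(x_w)+O(|P(x_w)|).
\]
Gronwall's lemma thus gives
\[
\big|m(x_w)-\Psi_w(m(x))\big|\leq Ce^{2|w|}\Big|\int_0^w|P(x_{w'})|\dw'\Big| .
\]
Any two points of the sphere satisfy $|m'-m''|\geq C^{-1}\sech(s'')\min\{1,|\zeta'-\zeta''|\}$, where the minimum is one if $m'$ is a pole. We apply this with $m'=m(x_w)$ and $m''=\Psi_w(m(x))$, for which $\sech s''\geq e^{-|w|}|Z(x)|$. Together with \eqref{fbounds}, we obtain
\[
|Z(x)|\,\big|\tilde u_w(\zeta(x),\zeta(x_w))-\tilde u_w(\zeta(x),\zeta(x)+iw)\big|\leq CRe^{6|w|}\Big|\int_0^w|P(x_{w'})|\dw'\Big| .
\]

We now replace $\beta_w$ by $\beta$, at a cost $O(R\eps|Z|)$ after integration in $w$. Then \eqref{key} produces the main term in \eqref{gradu}. Since $\eta(w)(1+|w|)e^{6|w|}$ is integrable, Minkowski's inequality gives
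\[
\|\mathcal S\|_{L^2}\leq CR\big(\|P\|_{L^2(\cU_t)}+\eps\|Z\|_{L^2}\big).
\]
By \eqref{coer}, this proves \eqref{gradu}.

The same bounds show that $U$ is Lipschitz at each time. It vanishes on $\{Z=0\}$, and so does its derivative almost everywhere there. We may therefore ignore this set below.

\textit{Step 4: Testing the equation.} Let $X$ be a Lipschitz tangent field along $m$, lifted in the same way as $m$. Since $\omega$ is skew and $\mathbf D_aD_bM$ is symmetric, integration by parts gives
\[
\int\la\tau,X\ra=-\int\la D_aM,\mathbf D_aX\ra=-\int\la A_a,\mathbf D_aX\ra-\int\la iD_FM,X\ra .
\]
We take $X=iU$, for which $\mathbf D_aX=i(\partial_au)Z-u\,m_3D_aM$ and $\partial_zu=0$. The three resulting terms are estimated as follows.

First, $\eps\int|D_FM||U|\leq CR\eps$. Second, \eqref{A} gives
\[
\la A_a,uD_aM\ra=\la Y,uD_1M\ra+\la-iY,uD_2M\ra+O(R\fe)=\la Y,uY\ra+O(R\fe)=O(R\fe).
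\]
Third, by \eqref{gradu} and \eqref{A},
\[
-\eps\int\la A_a,i(\partial_au)Z\ra=\int c\,y'(s)\la Y,\tilde\kappa Z\ra+O(\cE)+O\big(\|A\|_{L^2}\|\mathcal S\|_{L^2}\big).
\]
As $\|A\|_{L^2}^2\leq C\cE/\eps$, the last error is $O(R\cE+R\eps^2)$. Replacing $\tilde\kappa$ by $\beta\kappa$ costs $C\int|\rho||Y||Z|\leq C\cE$. Since $y'=1$ on $[-R,R]$, we arrive at
\begin{equation}\label{tested}
\Big|\eps\int\la\tau,iU\ra-I\Big|\leq CR(\cE+\eps)+C\int_{\{|s|>R\}}\beta|Y||Z| .
\end{equation}

On the other hand, the equation gives $\la\tau,iU\ra=\la\partial_tm,U\ra+\alpha\la\partial_tm,iU\ra$, and
\begin{equation}\label{damp}
\alpha\eps\int|\partial_tm||U|\leq CR\alpha\eps^{3/2}\|\partial_tm\|_{L^2}\leq CR\eps\big(1+\alpha\eps\|\partial_tm\|_{L^2}^2\big).
\end{equation}

\textit{Step 5: The tails.} Let $\vartheta\colon[-1,1]\to\R$ satisfy $\vartheta(0)=0$, with $\vartheta'$ equal to the indicator function of $\{|m_3|>\tanh R\}$. Then $|\vartheta|\leq2e^{-2R}$. We have $\eps\,n\cdot\nabla m_3=c|Z|^2+O(|P||Z|)$ and $c\geq1$. Hence
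\[
\int_{\{|s|>R\}}\beta|Z|^2\leq-\eps\int\vartheta(m_3)\Div(\beta n)+C\int_{\{|s|>R\}}\beta|P||Z| .
\]
By Young's inequality and \eqref{coer}, the left-hand side is at most $C\eps(e^{-2R}+\cE)$. Since $\int\beta|Y|^2\leq C\cE/\eps$, the last integral in \eqref{tested} is at most $C(e^{-2R}+\cE)$. Combining \eqref{dK}, \eqref{tested}, and \eqref{damp} concludes the proof.
\end{proof}

\section{Existence of calibrations and of well-prepared data}\label{SecExist}

\subsection{Existence of calibrations: Proof of Theorem~\ref{ThmExist}}
\begin{proof}
\textit{Step 1: The field $F$ on the wall.} The cylinder $\Gamma_t\times\R$ is foliated by the vertical translates of $\Sigma_t$, and $\nu_1,\nu_2$ is a normal frame for each of them. On this cylinder $g=1$ and $Dg=0$. Thus
\[
F=(\Div\nu_1)\nu_2+D_{\nu_1}\nu_2-(\Div\nu_2)\nu_1-D_{\nu_2}\nu_1 .
\]
Using $\nu_k\cdot D_{\nu_k}\nu_k=0$, we get
\[
F\cdot\nu_2=\Div_\Sigma\nu_1=-\mathbf H\cdot\nu_1,\qquad F\cdot\nu_1=-\Div_\Sigma\nu_2=\mathbf H\cdot\nu_2 .
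\]
The normal part of $F$ is therefore $F^\perp=-J\mathbf H$.

\textit{Step 2: An exact calibration.} As $\Omega$ is skew, we may define
\[
B:=(\mathrm{Id}-\alpha_0\Omega)^{-1}F .
\]
This field is smooth and supported in $\{|\rho|<2r\}$, and the left-hand side of \eqref{C2} vanishes. On the cylinder, $B^\perp-\alpha_0JB^\perp=-J\mathbf H$. Applying $J$ gives $(\alpha_0+J)B^\perp=\mathbf H$, so that $B^\perp=\mathbf V$.

Since $B$ does not depend on $z$, its flow carries each translate of $\Sigma_0$ to the corresponding translate of $\Sigma_t$. In particular, $\dot\rho=0$ on the cylinder. Hence $\dot\rho=O(\rho)$ and $\dot g=O(\rho^2)$.

A tangent vector $\tv$ carried by the flow satisfies $\dot\tv=D_\tv B$ and remains orthogonal to $\nu_k$. Differentiating $\tv\cdot\nu_k=0$ gives $\tv\cdot\dot\nu_k+\nu_k\cdot D_\tv B=0$ on the cylinder. By smoothness, \eqref{C1} follows.

\textit{Step 3: A conformal calibration.} Let $\kappa$ be the shear of $B$, and set
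\[
B':=B+\rho\beta\big((\operatorname{Re}\kappa)\nu_2-(\operatorname{Im}\kappa)\nu_1\big).
\]
Since $B'=B$ on the cylinder and $B'-B=O(\rho)$, the conditions \eqref{C1} and \eqref{C2} persist. As $D\rho=\nu_2$, on the cylinder we have
\[
B'_{11}=B_{11},\quad B'_{21}=B_{21},\quad B'_{22}=B_{22}+\operatorname{Re}\kappa,\quad B'_{12}=B_{12}-\operatorname{Im}\kappa .
\]
The shear of $B'$ therefore vanishes.
\end{proof}

\subsection{Well-prepared initial data}
\begin{lemma}\label{LemData}
For each $\eps\in(0,\frac12]$ there is a smooth $m^0\colon\T\to\Sph$ with $E_\eps[m^0]\leq C$, $\cE(0)\leq C\eps^2$, and $\|m_3^0-\chi(0)\|_{L^1}\leq C\eps$.
\end{lemma}

\begin{proof}
Extend $\Phi(\cdot,0)$ to be constant along normal lines. Define
\[
m_1^0+\sqrt{-1}\,m_2^0:=\beta\sech(c\rho/\eps)\,e^{\sqrt{-1}\,\Phi/\eps},
\]
and let $m^0_3$ be determined by $|m^0|=1$ and $\operatorname{sign}m_3^0=\operatorname{sign}\rho$. On $\{|\rho|\leq r\}$ this is the profile \eqref{profile}, so $m^0$ is smooth. There we have $\eps D\zeta=c(\nu_1+i\nu_2)+O(\rho)$, and \eqref{squares} gives
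\[
\fe\leq C\eps^{-2}\rho^2\sech^2(c\rho/\eps).
\]
On $\{|\rho|>r\}$ we have $|DM|\leq C\eps^{-1}e^{-r/\eps}$. Integration in $\rho$ yields the three bounds.
\end{proof}

\section*{Glossary of notation}
\noindent\begin{tabular}{ll}
$M$, $D$&lift of $m$ to $\T\times\R$, and derivative in $(x,z)$\\
$Z$, $i$&the field $e_3\times m$, and the rotation $m\times{}$ of tangent vectors\\
$\zeta=\varphi+is$&holomorphic coordinate on $\Sph\setminus\{\pm e_3\}$\\
$q_{ab}$&topological charge density\\
$\rho$, $n$, $\chi$&signed distance, normal, and phase function of $\Gamma_t$\\
$p$, $c$&$\nabla^\Gamma\Phi$ and $(1+|p|^2)^{1/2}$\\
$\nu_1$, $\nu_2$, $J$&normal frame and normal rotation of the graph $\Sigma_t$\\
$\omega$, $F$, $B$, $\kappa$&calibrating form, its divergence, velocity field, shear\\
$\fe$, $\cE$&relative energy density and relative energy\\
$Y$, $A$, $P$&deviations from the wall profile, see Lemma~\ref{LemCoer}
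\end{tabular}

\end{document}
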